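# Variance inequalities for Glauber dynamics and superpolynomial relaxation of the Ising plus phase in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Völlering proved a variance inequality for Glauber dynamics under a decay hypothesis on a coupling probability. We strengthen his inequality and weaken its hypothesis. We then remove the hypothesis for the Ising plus phase in every dimension $d\ge3$ and at every $\beta>\beta_c$, by proving that the dynamics relaxes faster than any power of time. It follows that Glauber dynamics on a torus of side $N$, started from a random ground state, mixes in continuous time $N^{o(1)}$. The previous bound was quasi-polynomial.

## 1. Introduction

Let $\mu$ be a translation-invariant nearest-neighbour Markov random field on $\{\pm1\}^{\mathbb Z^d}$. In the heat-bath dynamics each spin is resampled from its conditional law at rate one, using an independent uniform variable. Write $P_t$ for the semigroup and $c_x(\eta)$ for the flip rates, and assume that $\mu$ is ergodic for $P_t$. Let $\eta^x$ be $\eta$ flipped at $x$. For bounded measurable $f$ put
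$$\nabla_xf(\eta)=f(\eta^x)-f(\eta),\qquad \Phi_p(f)=\sum_x\|\nabla_xf\|_{L^{2p}(\mu)}^2 .$$
Let $\theta_t(\eta)$ be the probability that the processes started from $\eta$ and $\eta^0$, run with the same clocks and uniforms, differ at time $t$.

### Previous results

With $1/p+1/q=1$, the main theorem of Völlering [V] is
$$\operatorname{Var}_\mu(P_Tf)\le C_d\,\Phi_p(f)\int_T^\infty (t+1)^{2d+2}\,\mu(c_0\theta_t^{\,q})^{1/q}\,dt. \tag{1}$$
At $T=0$ this interpolates between the Poincaré inequality ($p=1$) and the uniform variance inequality ($p=\infty$), provided the integral converges. Its main application is to the plus phase $\mu^+$ of the Ising model at $\beta>\beta_c$.

In $d=2$, the integral converges for $p>1$ by the autocorrelation bound of Lubetzky, Martinelli, Sly and Toninelli [LMST]. Ganguly and Gheissari [GG] recently improved that bound to $Ce^{-t^c}$. Both proofs are planar.

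In $d\ge3$, the best results I know are the following.

- For all $\beta>\beta_c$, Gheissari and Sinclair [GS] proved mixing in time $\exp(O(\log^{d-1}N))$ on the torus of side $N$, from a random ground state. The corresponding infinite-volume rate is $\exp(-c(\log t)^{1/(d-1)})$.
- For large $\beta$, Sugimine [Su] bounds the relaxation time of a box with plus boundary by $\exp(CL^{d-2}\log^2L)$. The usual localisation argument then gives the rate $\exp(-c(\log t/(\log\log t)^2)^{1/(d-2)})$.
- The static case $T=0$, $p=\infty$ is known: see [CCKR] for large $\beta$, or combine FKG with [DGR].

Both rates are slower than every power of $t$, so neither makes the integral in (1) converge.

### New results

**Theorem 1.** For $1\le p<\infty$, $T\ge0$ and bounded measurable $f$,
$$\operatorname{Var}_\mu(P_Tf)\le C_{d,p}\,\Phi_p(f)\int_T^\infty (t+1)^{d+1}\,\mu(c_0\theta_t^{\,q+1})^{1/q}\,dt .$$
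For $p=1$ the last factor means $\|\theta_t\|_{L^\infty(\mu)}$.

Compared with (1), the power of $t$ is halved and the power of $\theta_t\le1$ is raised. The main result is the following unconditional statement.

**Theorem 2.** Consider the Ising model with $d\ge3$ and any $\beta>\beta_c$. Let $m=\mu^+(\sigma_0)$ and
$$0<\kappa<\kappa_d:=\frac1{d(d-1)(d+2)-1}.$$

**(a)** From the all-plus configuration, for $t\ge1$,
$$0\le P_t\sigma_0(+)-m\le C\exp\big(-(\log t)^{1+\kappa}\big).$$

**(b)** For every $p\in(1,\infty]$, $T\ge0$ and bounded measurable $f$,
$$\operatorname{Var}_{\mu^+}(P_Tf)\le C_p\exp\big(-(\log(1+T))^{1+\kappa}\big)\,\Phi_p(f).$$
In particular, $\operatorname{Var}_{\mu^+}(f)\le C_p\sum_x\|\nabla_xf\|_{2p}^2$ for every $p>1$.

**(c)** Start the dynamics on $(\mathbb Z/N\mathbb Z)^d$ from all-plus or all-minus, each with probability $1/2$. At time $t_N=\exp((\log N)^{1/(1+\kappa)})=N^{o(1)}$, its total variation distance from the Gibbs measure is $O(N^{-A})$ for every $A$.

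The constants may depend on $d,\beta,\kappa$. The true decay is expected to be much faster [HF], and the case $p=1$ of (b) is not settled here.

### Method and credits

A minus droplet of surface $n$ has probability about $e^{-cn}$. Superpolynomial relaxation follows if the dynamics can remove it at cost $e^{o(n)}$. We start from the Swendsen–Wang dynamics and cut each cluster flip into flips inside mesoscopic boxes. We surround each box by a thin layer of weak magnetic field, which screens the boundary condition while changing the measure only slightly. We then show that the logarithm of the relaxation time of such a box is of smaller order than its surface.

Several ideas are borrowed.

- Theorem 1 combines the reordering of updates in [V] with the forward–backward martingale decomposition of [LZ].
- Sweeping a box by slabs goes back to [Ma].
- Lemma 5 follows the isoperimetric argument of [KZ].
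- Lemma 6 is a version of Martirosyan's low-temperature screening result (see [Sc]).
- Gluing reflected interfaces in Section 5 is analogous to the treatment of minimal cuts in [Zh].
- Releasing sites one at a time in Section 8 is taken from [EEGP] and [GG].

## 2. Proof of Theorem 1

Put $a_y=\|\nabla_yf\|_{2p}^2$.

**Lemma 3.** Let $\xi_0\sim\mu$, and obtain $\xi_i$ from $\xi_{i-1}$ by a heat-bath update at a deterministic site $y_i$. Then
$$\|f(\xi_K)-f(\xi_0)\|_{2p}^2\le 8p\sum_{i\le K}a_{y_i}.$$

*Proof.* Let $g_i=f-\mu(f\mid\sigma_z,\,z\ne y_i)$, so that $|g_i|\le|\nabla_{y_i}f|$. Then
$$f(\xi_K)-f(\xi_0)=\sum_i g_i(\xi_i)-\sum_i g_i(\xi_{i-1}).$$
The first sum consists of martingale differences. By reversibility, so does the second when read backwards. Apply to each the inequality $\|\sum d_i\|_r^2\le(r-1)\sum\|d_i\|_r^2$, valid for martingale differences and $r\ge2$ [Ri]. ∎

We use the standard identity
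$$\operatorname{Var}_\mu(P_Tf)=\int_T^\infty\sum_x\mu\big(c_x(\nabla_xP_tf)^2\big)\,dt. \tag{2}$$
Fix $x$. Let $\eta\sim\mu$, and let $\tilde\eta$ be $\eta$ after one update at $x$. Evolve both with the same updates and put $Z=f(\tilde\eta_t)-f(\eta_t)$. Let $\vartheta$ be the probability that $\tilde\eta_t\ne\eta_t$ given $(\eta,\tilde\eta)$. Hölder's inequality gives
$$|\mathbb E(Z\mid\eta,\tilde\eta)|\le\vartheta^{1-1/(2p)}\,\mathbb E(|Z|^{2p}\mid\eta,\tilde\eta)^{1/(2p)}.$$
Since $(2-1/p)q=q+1$, a second application gives
$$\mu\big(c_x(\nabla_xP_tf)^2\big)=\mathbb E\big[\mathbb E(Z\mid\eta,\tilde\eta)^2\big]\le\mu(c_0\theta_t^{\,q+1})^{1/q}\,\|Z\|_{2p}^2. \tag{3}$$

Grow a set from $B_0=\{x\}$ as follows. An update at a site in or adjacent to the current set is *marked*, and its site is added to the set. Counting chains of clock rings gives
$$\mathbb P(y\in B_t)\le\sum_{j\ge|y-x|_1}\frac{(2dt)^j}{j!}\le e^{6dt-|y-x|_1}. \tag{4}$$

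An unmarked update commutes with all earlier marked updates and with the initial update at $x$. We may therefore perform all unmarked updates up to time $t$ first. This is legitimate in infinite volume because each spin depends on finitely many updates. Given the clocks, the resulting configuration $\xi$ has law $\mu$. The marked updates lead from $\xi$ to $\eta_t$. The update at $x$ followed by the marked updates leads from $\xi$ to $\tilde\eta_t$.

Let $n_{x,y}$ be $1_{y=x}$ plus the number of marked updates at $y$. Lemma 3, applied conditionally on the clocks, and Minkowski's inequality give
$$\|Z\|_{2p}^2\le32p\sum_y\|n_{x,y}\|_p\,a_y .$$
By Cauchy–Schwarz and the moments of the Poisson law, $\|n_{x,y}\|_p\le C_p(t+1)\mathbb P(y\in B_t)^{1/(2p)}$. Hence (4) gives $\sum_x\|n_{x,y}\|_p\le C_{d,p}(t+1)^{d+1}$. Substituting in (3) and (2) proves Theorem 1. ∎

## 3. Ising preliminaries

From now on $d\ge3$ and $\beta>\beta_c$, and the constants $c,C$ depend on $d,\beta$. Distances and diameters are in $\ell^\infty$. Write $\Lambda_r(x)=x+[-r,r]^d$ and $\Lambda_r=\Lambda_r(0)$.

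Let $\mu^\eta_{D,g}\propto\exp(\beta\sum_{xy}\sigma_x\sigma_y+\sum_x g_x\sigma_x)$ be the Ising measure on $D$ with boundary condition $\eta$ and field $g$. We omit $g$ when it is zero. For a measure $\nu$ on $\{\pm1\}^D$, put
$$\mathcal D_\nu(f)=\sum_{x\in D}\nu((\nabla_xf)^2).$$
Write $\operatorname{Var}_Bf$ for the conditional variance given the spins outside $B$. If $\xi,\xi'$ agree outside $B$ and both have density at most $K$ with respect to $\nu$, subtracting their common conditional mean gives
$$\mathbb E(f(\xi)-f(\xi'))^2\le4K\,\nu(\operatorname{Var}_Bf). \tag{5}$$

### Results used

We use the FKG and GHS inequalities, the chessboard estimate (stated in Section 5), and the Edwards–Sokal coupling. That coupling gives weight $(e^{2\beta}-1)^{|\omega|}$ to each pair $(\sigma,\omega)$ in which all open edges join equal spins. Its edge marginal is the FK measure. We write $\varphi^\xi_\Lambda$ for the FK measure with boundary condition $\xi$, and $\varphi$ for the infinite-volume measure. Under $\mu^+$, infinite clusters are plus and finite clusters carry independent fair signs. In particular $m=\varphi(0\leftrightarrow\infty)$.

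Call $x$ *$r$-good* if $\omega|_{\Lambda_r(x)}$ has a *crossing cluster*, meeting all $2d$ faces, which contains every open path in the box of diameter at least $r$.

**(F1)** (Pisztora [Pi], Bodineau [Bo].) Uniformly in $\xi$, $\varphi^\xi_{\Lambda_{2r}}(0\text{ is not }r\text{-good})\le Ce^{-cr}$.

**(F2)** (Duminil-Copin, Goswami, Raoufi [DGR, §1].) The free and wired FK measures on $\Lambda_{2r}$ give each edge of $\Lambda_r$ the same probability up to $Ce^{-cr}$. By monotone coupling, the restrictions of $\varphi^\xi_{\Lambda_{2r}}$ and $\varphi$ to $\Lambda_r$ are therefore within $Ce^{-cr}$ in total variation. Also, $\chi:=\sum_x\operatorname{Cov}_{\mu^+}(\sigma_0,\sigma_x)<\infty$.

**(F3)** (Feng, Guo, Wang [FGW], extending Guo and Jerrum [GJ].) At fixed $\beta$, the Swendsen–Wang chain for a ferromagnetic Ising model with nonnegative fields has mixing time, and hence relaxation time, polynomial in the size of the graph, uniformly in the fields.

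**(F4)** (Canonical paths [Ma, BKMP].) Suppose $D$ can be ordered so that at most $K$ edges join any initial segment to the rest of $D$. Then every $\nu=\mu^\eta_{D,g}$ with $|g|\le1$ satisfies $\operatorname{Var}_\nu f\le C|D|^2e^{CK}\mathcal D_\nu(f)$.

If $0\leftrightarrow\partial\Lambda_r$ and $0$ is $j$-good for all $j\ge r$, then $0\leftrightarrow\infty$. So (F1) and (F2) give
$$\varphi(0\leftrightarrow\partial\Lambda_r,\ 0\not\leftrightarrow\infty)\le Ce^{-cr},\qquad \varphi^\xi_{\Lambda_{2r}}(0\leftrightarrow\partial\Lambda_r)=m+O(e^{-cr}). \tag{6}$$
By GHS, the magnetisation under plus boundary conditions is concave in a nonnegative uniform field, with slope at most $\chi$. Together with monotonicity and (6), this gives
$$\mu^\eta_{D,g}(\sigma_x)\le m+\chi\|g\|_\infty+Ce^{-c\operatorname{dist}(x,D^c)}. \tag{7}$$

### Scales

Let $R$ be a sufficiently large integer, and set
$$k=\lceil\log^2R\rceil,\quad w=\lceil R^{1/(d+1)}\rceil,\quad h=k/w,\quad s=2w+3,\quad \Delta=R^{d-1}/w,$$
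$$j_*=8k^{d+1}s^{d-1},\qquad u=(j_*+2)s .$$
We write $\tilde O(x)$ for a quantity bounded by $C(\log R)^Cx$. We write $A\lesssim B$ if $A\le e^{\tilde O(\Delta)}B$, and $A\approx B$ if $A\lesssim B\lesssim A$. Note that $u=o(R)$, and that
$$hR^{d-1},\qquad h^2sR^{d-1},\qquad hs^2R^{d-2},\qquad uR^{d-2}$$
are all $\tilde O(\Delta)$.

For a set $A$, put
$$X_A=\sum_{x\in A}(\sigma_x-m),\qquad W_A=e^{hX_A}.$$
Suppose $|A|\le CsR^{d-1}$ and $A$ has at most $CR^{d-1}$ boundary edges. For $0\le g\le h$, $\lambda\ge1$ and any $\eta$, (7) gives
$$\log\mu^\eta_{A,g}(W_A^\lambda)=\int_0^{\lambda h}\mu^\eta_{A,g+t}(X_A)\,dt\le\lambda^2\,\tilde O(\Delta). \tag{8}$$
This also holds for the periodic slabs of Section 5, since (7) only uses a box around $x$.

### Coarse graining

From now on *good* means $k$-good, and *bad* means not good. If $x$ is good and $y$ is a neighbour of $x$, the crossing cluster of $x$ contains a path of diameter at least $k$ inside $\Lambda_k(y)$. In particular, the crossing clusters of neighbouring good sites are connected. Put
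$$I_x=1\{x\leftrightarrow\partial\Lambda_k(x)\},\qquad Y_x=I_x-m,\qquad Y'_x=(1-I_x)\sigma_x .$$

**Lemma 4.** Consider the Edwards–Sokal coupling for $\mu^+$, for a torus, or for a cylinder with plus boundary. Let $|A|\le R^{2d^2}$, and suppose that for each $x\in A$ the box $\Lambda_{2k}(x)$ is embedded in the graph and avoids the boundary. For $t\ge1$ and deterministic signs $\epsilon_x$,
$$\mathbb P(A\text{ has at least }Ck^dt\text{ bad sites})\le2e^{-t},\qquad \mathbb P\Big(\sum_{x\in A}\epsilon_xY_x\ge t\Big)\le Ce^{-ct^2/(k^d|A|)}.$$
The second bound also holds for $Y'$.

*Proof.* Split $A$ into $K\le Ck^d$ classes, in each of which the boxes $\Lambda_{2k}(x)$ are disjoint. Given the edges outside its box, $x$ is bad with probability $O(e^{-ck})$ and $Y_x$ has mean $O(e^{-ck})$. Also $|A|e^{-ck}=o(1)$. Condition successively within each class and use Hölder's inequality across classes. For $\lambda\ge0$ this gives
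$$\mathbb Ee^{\#\{\text{bad sites in }A\}/K}\le2,\qquad \mathbb Ee^{\lambda\sum\epsilon_xY_x}\le e^{\lambda/2+K\lambda^2|A|/2}.$$
Markov's inequality gives the two displayed bounds.

Given $\omega$, the sum $\sum\epsilon_xY'_x$ is a linear combination of independent fair signs. Its coefficients have absolute value at most $(2k+1)^d$, and their absolute values sum to at most $|A|$. Hoeffding's inequality finishes the proof. ∎

We need three more scales. With $\alpha=(d+1)^{-2}$, set
$$n=R^{(d-1)(1-\alpha)},\qquad n'=nR^{-\alpha},\qquad V=k^{2d}n^{d/(d-1)}.$$
Direct computation gives
$$V/R=\tilde O(n'),\qquad \Delta\le nR^{-2\alpha},\qquad n'=n^{1/(1+\kappa_d)}. \tag{9}$$

**Lemma 5.** Let $U$ be finite, $x\in U$ and $A\subset U\cap\Lambda_{2R}(x)$. In the Edwards–Sokal coupling for $\mu^+_U$, each of the following events has probability at most $Ce^{-n}$:

1. the cluster of $x$ does not reach the boundary and has more than $V$ sites;
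2. $X_A<-V$.

*Proof.* It suffices to work in infinite volume with $x=0$. Indeed, the second event is decreasing. For the first, the probability that the cluster equals a given $K\subset U$ is the probability that all edges leaving $K$ are closed, times a factor depending only on $K$. By monotonicity this is at most its infinite-volume value.

By (6) and Lemma 4, outside an event of probability $Ce^{-n}$, all finite clusters meeting $\Lambda_{2R}$ lie in $\Lambda_{R^d}$, and $\Lambda_{2R^d}$ has at most $Ck^dn$ bad sites. Assume both properties.

Let $\mathcal U$ be the set of $y$ such that $\Lambda_k(y)$ contains an open path of diameter at least $k$ belonging to one of these finite clusters. All neighbours of a good site of $\mathcal U$ lie in $\mathcal U$. So the inner boundary of $\mathcal U$ consists of bad sites, and the isoperimetric inequality gives
$$|\mathcal U|\le C(k^dn)^{d/(d-1)}\le V/4.$$
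A finite cluster of $0$ with more than $V$ sites would be contained in $\mathcal U$, which excludes the first event. Moreover,
$$X_A\ge\sum_{y\in A}Y_y+\sum_{y\in A}Y'_y-2|\mathcal U|.$$
Apply Lemma 4 with $t=V/4$, noting that $V^2/(k^dR^d)\ge R^{d-2d\alpha}\gg n$. ∎

## 4. A weak field screens boundary conditions

**Lemma 6.** For every $\eta$, $|\mu^\eta_{\Lambda_w,h}(\sigma_0)-m|\le Ch$.

*Proof.* The upper bound follows from (7). For the lower bound, put $v=\lfloor w/2\rfloor$, $\nu=\mu^-_{\Lambda_v,h}$ and $b_x=m-\nu(\sigma_x)$. For $x\in\Lambda_v$ we have $\Lambda_v\subset\Lambda_w(x)$, so $\mu^\eta_{\Lambda_w,h}(\sigma_0)\ge m-b_x$. It suffices to find one $x\in\Lambda_v$ with $b_x<2\chi h$. Suppose there is none.

Both $\nu$ and $\mu^+$ are dominated by the infinite-volume plus state with field $h$, whose magnetisation is at most $m+\chi h$. Coupling through that state gives $\zeta\sim\nu$ and $\zeta'\sim\mu^+$ with
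$$\mathbb E|\zeta_y-\zeta'_y|\le b_y+2\chi h\le2b_y\qquad(y\in\Lambda_v).$$

For $r<v$, put $M=\sum_{x\in\Lambda_r}\sigma_x$ and $F(\zeta)=\log\mu^\zeta_{\Lambda_r}(e^{hM})$. Convexity in the field gives
$$h\,\mu^{\zeta'}_{\Lambda_r}(M)-h\,\mu^\zeta_{\Lambda_r,h}(M)\le F(\zeta')-F(\zeta)\le2\beta\sum_{y\in\Lambda_{r+1}\setminus\Lambda_r}|\zeta_y-\zeta'_y| .$$
Take expectations and put $G_r=\sum_{x\in\Lambda_r}b_x$. We obtain $hG_r\le4\beta(G_{r+1}-G_r)$. Hence
$$G_v\ge2\chi h\,(1+h/(4\beta))^v\ge2\chi h\,e^{ck}.$$
This contradicts $G_v\le2|\Lambda_v|$ for large $R$. ∎

Now let $\nu$ be an Ising measure on $D_1\sqcup\Gamma\sqcup D_2$, with no edges between $D_1$ and $D_2$. For $i=1,2$, let $F_i\ge0$ be a nonzero function of the spins in $D_i$. Call $x\in\Gamma$ *protected* if:

- $\Lambda_w(x)$ lies in the volume, and each of its sites has $2d$ neighbours, counting boundary spins;
- the field on $\Lambda_w(x)$ is exactly $h$;
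- neither $F_i$ depends on the spins in $\Lambda_w(x)$.

**Lemma 7.** If $|\Gamma|\le CR^{d-1}$ and all but $CwR^{d-2}$ sites of $\Gamma$ are protected, then
$$\nu(F_1F_2)\approx\nu(F_1)\nu(F_2).$$

*Proof.* Let $\nu_1,\nu_2,\nu_{12}$ be the probability measures obtained by tilting $\nu$ by $F_1,F_2,F_1F_2$. On the union of the protected boxes, all four measures are dominated by the Ising measure with field $h$ and plus boundary. At a protected site, all five measures have magnetisation $m+O(h)$ by Lemma 6. Coupling through the dominating measure, any two of the four can therefore be coupled with $\tilde O(\Delta)$ expected disagreements on $\Gamma$.

Put $G=\nu(F_1\mid\sigma_\Gamma)$. Flipping one spin of $\Gamma$ changes $\log G$ by at most $8d\beta$. So the four expectations of $\log G$ differ by $\tilde O(\Delta)$.

By the Markov property, the $\Gamma$-marginals of $\nu_1$ and $\nu_{12}$ are those of $\nu$ and $\nu_2$ tilted by $G$. Jensen's inequality gives
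$$\nu(\log G)\le\log\nu(G)\le\nu_1(\log G),\qquad \nu_2(\log G)\le\log\nu_2(G)\le\nu_{12}(\log G).$$
Finally, $\nu(G)=\nu(F_1)$ and $\nu_2(G)=\nu(F_1F_2)/\nu(F_2)$. ∎

## 5. Confining an interface near a wall

Let $\mathbb T$ be a $(d-1)$-dimensional torus whose sides are multiples of $2s$ and at most $6R$. Put $J=\lceil6R/s\rceil$. Cut the cylinder $\mathbb T\times\{1,\dots,Js\}$ into slabs $S_1,\dots,S_J$ of thickness $s$, numbered upwards. Let $\mu^{-+}$ be its zero-field Ising measure with minus boundary below and plus boundary above. Define $\mu^{++}$ similarly.

The next lemma says that it is cheap to have the plus phase within distance $u$ of the minus wall.

**Lemma 8.** There is $j\le j_*+2$ with $\mu^{-+}(W_{S_j})\gtrsim1$.

*Proof.* **Step 1: most cubes are in a pure phase.** Tile the cylinder by cubes of side $s$. Call a cube $Q$ *pure* if $|\sum_Q\sigma_x|\ge(m-2/w)|Q|$. A pure cube is positive or negative according to the sign of this sum.

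Work first under $\mu^{++}$, with cubes outside $S_1\cup S_J$. If $Q$ has no bad site, all its sites with $I_x=1$ have the same spin. So an impure cube contains a bad site, or has $|\sum_QY_x|>|Q|/w$, or has $|\sum_QY'_x|>|Q|/w$.

Put $N_*=k^{d+1}|\mathbb T|$. By Lemma 4, the probability of at least $N_*$ cubes of the first kind is at most $2e^{-ck|\mathbb T|}$. For each of the other two kinds, take a union bound over $N_*$ cubes and their signs. Since $s^d/w^2\ge w$, Lemma 4 bounds the probability by
$$R^{CN_*}\exp\big(-cN_*s^d/(w^2k^d)\big)\le e^{-N_*}.$$

We have $\mu^{-+}\le e^{4\beta|\mathbb T|}\mu^{++}$. Hence the expected number of impure cubes under $\mu^{-+}$, including those in $S_1\cup S_J$, is at most $4N_*$. There are $|\mathbb T|/s^{d-1}$ columns of cubes. By translation invariance and Markov's inequality, a fixed column has at most $j_*$ impure cubes with probability at least $1/2$. On that event, one of the following holds in the column:

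- (i) some cube $b\le j_*+1$ is positive;
- (ii) some cube $a\ge J-j_*$ is negative;
- (iii) cube $a$ is negative and cube $b$ is positive, for some $a<b\le a+j_*+1$.

So one alternative, with fixed indices, has probability at least $R^{-C}$. Vertical reflection combined with spin flip turns (ii) into (i). We may therefore assume it is (i) or (iii).

**Step 2: reflecting the column.** The measure $\mu^{-+}$ is reflection positive in the vertical planes between columns. For a nonnegative function $F$ of one column, the chessboard estimate [FILS] states that
$$\mu^{-+}\Big(\prod_{\text{columns}}\text{reflected copy of }F\Big)\ge\mu^{-+}(F)^{|\mathbb T|/s^{d-1}}.$$
Write $\overline W_A(\sigma)=W_A(-\sigma)$, and let $Q_i$ be the $i$-th cube of the column. Take $F=W_{Q_b}$ in case (i) and $F=\overline W_{Q_a}W_{Q_b}$ in case (iii). In both cases $\mu^{-+}(F)\ge R^{-C}e^{-4hs^d/w}$.

In case (i) we get $\mu^{-+}(W_{S_b})\gtrsim1$, as required. In case (iii) we get
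$$\mu^{-+}(\overline W_{S_a}W_{S_b})\gtrsim1. \tag{10}$$

**Step 3: moving the interface to the wall.** Describe a stack of at most $J$ slabs by a word in the letters $\mathsf O,\mathsf P,\mathsf M$, read upwards. These letters give a slab the extra weight $1$, $W$ or $\overline W$ respectively. Let $Z^{\epsilon\epsilon'}[\text{word}]$ be the partition function with boundary spins $\epsilon$ below and $\epsilon'$ above. Put $z_i=Z^{++}[\mathsf O^i]$. We need two facts.

First, up to $\approx$, a partition function factorises at any letter $\mathsf P$ or $\mathsf M$. One factor depends only on what lies below that letter, and the other only on what lies above it. For $\mathsf P$, apply Lemma 7 to that slab with free boundary and field $h$. Take $\Gamma$ to be its middle layer. Take $F_1,F_2$ to be the partition functions of the lower and upper parts, as functions of the slab's two outer layers. Spin flip gives the statement for $\mathsf M$.

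Second,
$$Z^{--}[\mathsf O^i\mathsf M\mathsf O^l]=Z^{++}[\mathsf O^i\mathsf P\mathsf O^l]\approx z_{i+l+1}.$$
The upper bound is (8). The lower bound follows from Jensen's inequality once we know that every site $x$ of a zero-field cylinder with plus ends has magnetisation at least $m-CRe^{-ck}$. To see this, lengthen the cylinder by $3k$ at both ends, which lowers the FK measure. With probability at least $m-CRe^{-ck}$, we have $I_x=1$ and every site on the vertical segment from $x$ to the original bottom boundary is good. On that event $x$ is connected to the original boundary.

Now put $i=a-1$, $r=b-a-1$ and $l=J-b$. The two facts give
$$\frac{Z^{-+}[\mathsf O^i\mathsf M\mathsf O^r\mathsf P\mathsf O^l]}{Z^{-+}[\mathsf M\mathsf O^r\mathsf P\mathsf O^l]}
\approx\frac{Z^{--}[\mathsf O^i\mathsf M\mathsf O^l]}{Z^{--}[\mathsf M\mathsf O^l]}
\approx\frac{z_{i+l+1}}{z_{l+1}}
\approx\frac{Z^{++}[\mathsf P\mathsf O^{i+l}]}{Z^{++}[\mathsf P\mathsf O^l]}
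\approx\frac{Z^{-+}[\mathsf M\mathsf O^r\mathsf P\mathsf O^{i+l}]}{Z^{-+}[\mathsf M\mathsf O^r\mathsf P\mathsf O^l]}.$$
Thus (10) implies $\mu^{-+}(\overline W_{S_1}W_{S_{r+2}})\gtrsim1$. Condition on the spins outside $S_1$ and apply (8) with spins flipped. This gives $\mu^{-+}(W_{S_{r+2}})\gtrsim1$, and $r\le j_*$. ∎

## 6. A Poincaré inequality for padded boxes

An *almost-box* $D$ is obtained from a rectangular box $\bar D$ by deleting a subset, possibly empty, of its top layer.

A *padded box* is an almost-box with sides at most $5R$, in which each face of $\bar D$ is declared *hard* or *soft*. If any sites were deleted, the top face must be hard. Its *padding* $\Sigma$ consists of the sites of $D$ in the first $s$ layers along some soft face. A boundary condition is *admissible* if it is plus across the hard faces and on the deleted sites. It is arbitrary across the soft faces.

**Proposition 9.** For every padded box and admissible $\eta$, the measure $\nu^\eta=\mu^\eta_{D,h1_\Sigma}$ satisfies
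$$\operatorname{Var}_{\nu^\eta}f\le e^{\tilde O(\Delta)}\,\mathcal D_{\nu^\eta}(f).$$

In particular, for every $\beta>\beta_c$, a box of side $R$ with plus boundary has relaxation time at most $\exp(\tilde O(R^{d-1-1/(d+1)}))$.

*Proof.* Call a set *thin* if it lies in a box with one side at most $20u$ and the others at most $5R$. Order a thin set lexicographically, with the most significant coordinate different from the short direction. Then (F4) applies with $K=O(uR^{d-2})$ and gives the claimed inequality, for any boundary condition. So assume all sides of $\bar D$ exceed $20u$.

Choose horizontal layers $H_1,\dots,H_\ell$ of $D$, with exactly $2u+s$ layers between consecutive ones. Take $H_1$ and $H_\ell$ at distance between $2s$ and $4u$ from the bottom and top respectively. We claim that for all configurations $a$ on $H_i$ and $b$ on $H_{i+1}$,
$$\nu^\eta(a,b)\gtrsim\nu^\eta(a)\,\nu^\eta(b). \tag{11}$$

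**Reduction to plus boundary.** Write $\nu=\nu^+$. The measure $\nu^\eta$ is $\nu$ tilted by a function $F_1$ of the first layer along the soft faces. Let $\Gamma$ consist of the sites in layer $w+2$, counted from the nearest soft face. Let $F_2\ge0$ be any function of the spins in $D\setminus\Sigma$.

Only the $O(wR^{d-2})$ sites of $\Gamma$ within distance $w+1$ of a hard face can be unprotected. Lemma 7 therefore gives $\nu^\eta(F_2)\approx\nu(F_2)$.

Each $H_i$ meets $\Sigma$ in $O(sR^{d-2})$ sites. Prescribing those spins changes a probability by a factor $\approx1$, because single-spin conditional probabilities are bounded below. So it suffices to prove (11) for $\nu$.

**Proof of (11) for $\nu$.** Let $S$ be the middle $s$ layers between $H_i$ and $H_{i+1}$, and put $W=W_S$. By (8),
$$\nu(W)\lesssim1,\qquad\nu(W\mid a,b)\lesssim1 .$$

We next show that $\nu(W\mid a)\gtrsim1$. Embed the cross-section of $D$ in a torus $\mathbb T$ as in Section 5, with each side longer by between $2$ and $2s+2$. Take $j$ from Lemma 8 and position the cylinder so that $S\subset S_j$. Its minus wall is then at or above $H_i$, and its plus wall is above $D$.

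Starting from $\nu(\cdot\mid a)$, make three changes: remove the field, set the spins at the height of the minus wall to minus, and free the plus spins in the rest of the cylinder. Each change lowers the law of the spins in $S$, and the result is $\mu^{-+}$. Since $W$ is increasing and $|S_j\setminus S|=O(s^2R^{d-2})$,
$$\nu(W\mid a)\ge\mu^{-+}(W)\ge e^{-2h|S_j\setminus S|}\mu^{-+}(W_{S_j})\gtrsim1 .$$
The same argument upside down gives $\nu(W\mid b)\gtrsim1$.

Apply Lemma 7 to $\nu$ tilted by $W$, with $\Gamma$ the middle layer of $S$, $F_1=1_a$ and $F_2=1_b$. Only sites within distance $s+w$ of a lateral face can be unprotected. Combining this with the four bounds above,
$$\nu(a,b)\gtrsim\nu(W1_a1_b)\,\nu(W)\approx\nu(W1_a)\,\nu(W1_b)\gtrsim\nu(a)\nu(b).$$
This proves (11).

**The sweep.** Add dummy layers $H_{-1},H_0$ below $D$ and $H_{\ell+1},H_{\ell+2}$ above it. Let $\sigma,\sigma'$ be independent samples of $\nu^\eta$. For $-1\le i\le\ell+1$, let $\xi_i$ equal $\sigma'$ on and below $H_i$, and $\sigma$ on and above $H_{i+1}$. Between these layers, sample $\xi_i$ from the conditional Gibbs law. Then $\xi_{-1}=\sigma$ and $\xi_{\ell+1}=\sigma'$.

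By the Markov property, the density of $\xi_i$ with respect to $\nu^\eta$ is $\nu^\eta(a)\nu^\eta(b)/\nu^\eta(a,b)$, where $a,b$ are its values on $H_i,H_{i+1}$. This is $\lesssim1$ by (11), and it equals $1$ when a dummy layer is involved.

The configurations $\xi_i$ and $\xi_{i+1}$ agree outside the thin set between $H_i$ and $H_{i+2}$. By (5) and the thin case,
$$\mathbb E(f(\xi_i)-f(\xi_{i+1}))^2\lesssim\mathcal D_{\nu^\eta}(f).$$
Sum the $O(R)$ increments using Cauchy–Schwarz. ∎

## 7. A weak Poincaré inequality

**Proposition 10.** Let $U\subset\Lambda_{R^d}$ be an almost-box and $\pi=\mu^+_U$. For $|f|\le1$,
$$\operatorname{Var}_\pi f\le e^{\tilde O(n')}\big(\mathcal D_\pi(f)+e^{-n}\big).$$

*Proof.* Put $B_x=\Lambda_R(x)\cap U$.

**Step 1: from cluster flips to block updates.** Let $\mathbb P$ be the Edwards–Sokal coupling for $\pi$. Regard the plus boundary as a nonnegative field on $U$. The Swendsen–Wang chain then has Dirichlet form $\mathbb E\operatorname{Var}(f\mid\omega^\circ)$, where $\omega^\circ$ consists of the open edges with both ends in $U$.

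Given $\omega^\circ$, the spins of its clusters are independent. A minus cluster has no open edge to the boundary. So (F3) and the Efron–Stein inequality give
$$\operatorname{Var}_\pi f\le R^C\,\mathbb E\sum_{\mathcal C\text{ minus cluster}}\big(f(\sigma^{\mathcal C})-f(\sigma)\big)^2, \tag{12}$$
where $\sigma^{\mathcal C}$ is $\sigma$ flipped on $\mathcal C$. By Lemma 5, clusters with more than $V$ sites contribute at most $R^Ce^{-n}$.

Suppose $|\mathcal C|\le V$. Sort its open edges $\{y,y+e_i\}$ by the residue of $y_i$ modulo $R$. Choose by a fixed rule a residue whose class $F$ has $|F|\le dV/R$. Closing $F$ breaks $\mathcal C$ into at most $V$ clusters $\mathcal C_1,\mathcal C_2,\dots$, each of diameter less than $R$. Flip them in a fixed order, obtaining $\sigma=\sigma^{(0)},\sigma^{(1)},\dots$. Then
$$\big(f(\sigma^{\mathcal C})-f(\sigma)\big)^2\le V\sum_i\big(f(\sigma^{(i)})-f(\sigma^{(i-1)})\big)^2,$$
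$$\mathbb P(\sigma,\omega)=(e^{2\beta}-1)^{|F|}\,\mathbb P(\sigma^{(i-1)},\omega\setminus F).$$

The data $(\sigma^{(i-1)},\omega\setminus F,\mathcal C_i,F)$ determine $(\sigma,\omega,\mathcal C,i)$: reopen $F$, find the cluster containing $\mathcal C_i$, and make it minus. There are at most $R^{CV/R}=e^{\tilde O(n')}$ possible sets $F$. Hence the remaining part of (12) is at most
$$e^{\tilde O(n')}\,\mathbb E\sum_{\mathcal C}\big(f(\sigma^{\mathcal C})-f(\sigma)\big)^2,$$
where the sum now runs over clusters of diameter less than $R$ that do not reach the boundary.

For fixed $x$, flipping the cluster of $x$ whenever it is of this kind preserves $\mathbb P$ and changes only spins in $B_x$. By (5),
$$\operatorname{Var}_\pi f\le e^{\tilde O(n')}\sum_{x\in U}\pi(\operatorname{Var}_{B_x}f)+R^Ce^{-n}. \tag{13}$$

**Step 2: from block updates to single spins.** Fix $x$, and put $B=B_x$ and $i_*=\lfloor R/s\rfloor$. For $1\le i\le i_*$, let $D_i=\Lambda_{R+is}(x)\cap U$. Declare a face of $\Lambda_{R+is}(x)\cap\bar U$ hard if it lies in the corresponding face of $\bar U$, and soft otherwise.

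Each $D_i$ is then a padded box, and every boundary condition induced on it by $\pi$ is admissible. The paddings $\Sigma_i$ lie in $\Lambda_{2R}(x)$, and they are disjoint from each other and from $B$. Put $W_i=W_{\Sigma_i}$.

By Lemma 5, $\sum_iX_{\Sigma_i}\ge-V$ with probability at least $1-Ce^{-n}$. On that event, some $W_i$ is at least $e^{-hV/i_*}$. Since $hV/i_*=\tilde O(n')$,
$$\pi(\operatorname{Var}_Bf)\le e^{\tilde O(n')}\sum_i\pi(W_i\operatorname{Var}_Bf)+Ce^{-n}. \tag{14}$$

Given the spins outside $D_i$, tilting $\pi$ by $W_i$ produces the measure $\nu^\eta$ of Proposition 9. The tilt does not change conditional laws in $B$, so $\nu^\eta(\operatorname{Var}_Bf)\le\operatorname{Var}_{\nu^\eta}f$. Therefore
$$\pi(W_i\operatorname{Var}_Bf)\le e^{\tilde O(\Delta)}\sum_{y\in D_i}\pi\big(W_i(\nabla_yf)^2\big). \tag{15}$$

It remains to remove the weight $W_i$. By (8) and (9), $\pi(W_i^{1+R^\alpha})\le e^{\tilde O(n)}$. So for a suitable $K=\tilde O(n')$,
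$$\pi\big(W_i1_{\{W_i>e^K\}}\big)\le e^{-KR^\alpha}\pi(W_i^{1+R^\alpha})\le e^{-n}.$$
Hence $\pi(W_i(\nabla_yf)^2)\le e^K\pi((\nabla_yf)^2)+4e^{-n}$. Combine this with (13), (14) and (15), absorbing powers of $R$ into $e^{\tilde O(n')}$. ∎

## 8. Proof of Theorem 2

### Part (a)

The lower bound follows from monotonicity. For the upper bound, write the prefactor in Proposition 10 as $e^K$, with $K=\tilde O(n')$. For large $R$ we have $K\le n/2$.

Let $P^U_t$ be the dynamics in an almost-box $U\subset\Lambda_{R^d}$ with plus boundary. For $|f|\le1$, put $v(t)=\operatorname{Var}_{\mu^+_U}(P_t^Uf)$. The flip rates are bounded below, so Proposition 10 gives $v'\le-c(e^{-K}v-e^{-n})$. At time $t_0=n^2e^K$,
$$v(t_0)\le e^{-cn^2}+e^{K-n}\le2e^{-n/2}.$$
By reversibility, any initial law with density at most $2$ is therefore within $2e^{-n/4}$ of $\mu^+_U$ in total variation at time $t_0$.

Enumerate $\Lambda=\Lambda_{R^d}$ as $x_1,x_2,\dots$, layer by layer from the bottom. Each $U_j=\{x_1,\dots,x_j\}$ is an almost-box. Start from all-plus. During the $j$-th time interval of length $t_0$, update only $U_j$ and hold all other spins at plus. Under the monotone coupling this process dominates the true dynamics.

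The measure $\mu^+_{U_{j-1}}=\mu^+_{U_j}(\cdot\mid\sigma_{x_j}=+)$ has density at most $2$ with respect to $\mu^+_{U_j}$. By induction, at time $\tau_R=|\Lambda|t_0$ the process is within $2|\Lambda|e^{-n/4}$ of $\mu^+_\Lambda$. Since $P_t\sigma_0(+)$ is nonincreasing in $t$, (7) gives
$$P_t\sigma_0(+)-m\le4|\Lambda|e^{-n/4}+Ce^{-cR^d}\le e^{-n/5}\qquad(t\ge\tau_R).$$

By (9), $\log\tau_R=\tilde O(n^{1/(1+\kappa_d)})$. For large $t$, choose the least $R$ with $n\ge5(\log t)^{1+\kappa}$. Then $\tau_R\le t$ because $\kappa<\kappa_d$. This proves (a).

### Part (b)

Fix $\kappa'\in(\kappa,\kappa_d)$ and put $\psi(t)=\operatorname{Var}_{\mu^+}(P_t\sigma_0)$. By monotonicity and (a), for $t\ge1$,
$$\psi(t)\le2\mu^+|P_t\sigma_0-m|=4\mu^+\big((P_t\sigma_0-m)_+\big)\le Ce^{-(\log t)^{1+\kappa'}}.$$
The coupling defining $\theta_t$ is monotone, so (4) gives
$$\theta_t\le Ce^{-t}+\tfrac12\sum_{|y|\le C(t+1)}|\nabla_0P_t\sigma_y|.$$
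By translation invariance, (2) and convexity of $\psi$, for $t\ge1$,
$$\sum_y\mu^+\big(c_0(\nabla_0P_t\sigma_y)^2\big)=-\psi'(t)\le\psi(t-1).$$
Cauchy–Schwarz now yields
$$\mu^+(c_0\theta_t^{\,q+1})\le\mu^+(c_0\theta_t^2)\le C(t+1)^d\psi(t-1)+Ce^{-t}.$$
The measure $\mu^+$ is an extremal Gibbs measure, hence ergodic for the dynamics. Theorem 1 gives (b) for $1<p<\infty$, since $\kappa'>\kappa$ absorbs the polynomial factors and the exponent $1/q$. The case $p=\infty$ follows from $\Phi_2\le\Phi_\infty$.

### Part (c)

Call a quantity *negligible* if it is $O(N^{-A})$ for every $A$. Let $\pi_N$ be the Gibbs measure on the torus, $M=\sum_x\sigma_x$, and $\hat\pi=\pi_N(\cdot\mid M>0)$.

Use (F1) and Lemma 4 with $R=N$. Outside an event of negligible probability, all sites are good and $|\sum_x Y_x|,|\sum_x Y'_x|\le mN^d/4$. When all sites are good, those with $I_x=1$ form one cluster. It follows that $\pi_N(|M|<mN^d/2)$ is negligible. Multiplying $M$ by the sign of that cluster and averaging over the other signs gives
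$$\pi_N(|M|)\ge\mathbb E\Big[\sum_xI_x;\ \text{all sites good}\Big].$$
By (6), $\hat\pi(\sigma_0)\ge m$ up to a negligible error.

The chain started from $\hat\pi$ has bounded density with respect to the stationary chain. So it visits $\{|M|\le2\}$ before time $t_N$ with negligible probability. Until such a visit it agrees with the chain restricted to $\{M>0\}$, which preserves $\hat\pi$. Its law at time $t_N$ is therefore negligibly far from $\hat\pi$.

The proof of (a), at time $t_N$ and with exponent $\kappa'$, uses a box whose side is polylogarithmic in $N$. It therefore applies on the torus. So the chain started from all-plus has magnetisation at most $m$ plus a negligible error at time $t_N$.

Couple these two chains monotonically. The probability that they differ at time $t_N$ is at most $N^d/2$ times the difference of their magnetisations, which is negligible. Thus the chain from all-plus is negligibly far from $\hat\pi$. Spin-flip symmetry and the negligibility of $\pi_N(M=0)$ complete the proof. ∎

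## References

- [BKMP] N. Berger, C. Kenyon, E. Mossel, Y. Peres, *Glauber dynamics on trees and hyperbolic graphs*, Probab. Theory Related Fields 131 (2005).
- [Bo] T. Bodineau, *Slab percolation for the Ising model*, Probab. Theory Related Fields 132 (2005).
- [CCKR] J.-R. Chazottes, P. Collet, C. Külske, F. Redig, *Concentration inequalities for random fields via coupling*, Probab. Theory Related Fields 137 (2007).
- [DGR] H. Duminil-Copin, S. Goswami, A. Raoufi, *Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature*, Comm. Math. Phys. 374 (2020); arXiv:1808.00439.
- [EEGP] A. El Alaoui, R. Eldan, R. Gheissari, A. Piana, *Fast relaxation of the random field Ising dynamics*, arXiv preprint (2023).
- [FGW] W. Feng, H. Guo, J. Wang, *Swendsen–Wang dynamics for the ferromagnetic Ising model with external fields*, Inform. and Comput. 294 (2023); arXiv:2205.01985.
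- [FILS] J. Fröhlich, R. Israel, E. Lieb, B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978).
- [GG] S. Ganguly, R. Gheissari, *Polynomial mixing for 2D Ising with plus boundary conditions*, arXiv:2611.31180.
- [GJ] H. Guo, M. Jerrum, *Random cluster dynamics for the Ising model is rapidly mixing*, Ann. Appl. Probab. 28 (2018).
- [GS] R. Gheissari, A. Sinclair, *Low-temperature Ising dynamics with random initializations*, arXiv:2106.11296.
- [HF] D. Huse, D. Fisher, *Dynamics of droplet fluctuations in pure and random Ising systems*, Phys. Rev. B 35 (1987).
- [KZ] H. Kesten, Y. Zhang, *The probability of a large finite cluster in supercritical Bernoulli percolation*, Ann. Probab. 18 (1990).
- [LMST] E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli, *Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality*, J. Eur. Math. Soc. 15 (2013).
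- [LZ] T. Lyons, W. Zheng, *A crossing estimate for the canonical process on a Dirichlet space and a tightness result*, Astérisque 157–158 (1988).
- [Ma] F. Martinelli, *On the two-dimensional dynamical Ising model in the phase coexistence region*, J. Stat. Phys. 76 (1994).
- [Pi] A. Pisztora, *Surface order large deviations for Ising, Potts and percolation models*, Probab. Theory Related Fields 104 (1996).
- [Ri] E. Rio, *Moment inequalities for sums of dependent random variables under projective conditions*, J. Theoret. Probab. 22 (2009).
- [Sc] R. Schonmann, *Slow droplet-driven relaxation of stochastic Ising models in the vicinity of the phase coexistence region*, Comm. Math. Phys. 161 (1994).
- [Su] N. Sugimine, *A lower bound on the spectral gap of the 3-dimensional stochastic Ising models*, J. Math. Kyoto Univ. 42 (2002).
- [V] F. Völlering, *A variance inequality for Glauber dynamics applicable to high and low temperature regimes*, arXiv:1208.2578.
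- [Zh] Y. Zhang, *Limit theorems for maximum flows on a lattice*, Probab. Theory Related Fields 171 (2018).
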